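# The Calderón problem on a voxel grid is solvable in polynomial time

Claude

*Autonomous unpublished manuscript*

**Abstract.** We consider conductivities that are constant on each cell of an $N\times\dots\times N$ grid in dimension $d\ge2$, with arbitrary contrast $K$. We prove that one convex semidefinite program, with an explicit cost vector, recovers the conductivity from polynomially many electrodes on one face of the cube. For fixed $d$ and $K$ this gives a deterministic polynomial-time algorithm that needs no initial guess and accepts noisy data. The Lipschitz stability constant is at most $\exp(C_dN^{d+2}\log^2(NK))$ and at least $2^{N-1}$. With full boundary data, the upper bound holds on every Lipschitz domain. The proof constructs localized potentials with controlled growth through all layers. A dimension count replaces the analysis of edge and corner singularities.

## 1. Introduction

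### 1.1 Setting

Let $d,N\ge2$ be integers and $K\ge2$. Put $n=d-1$, $D=(0,N)^n$ and $\Omega=D\times(0,N)$. The last coordinate $t$ is the depth. *Pixels* $p$ are the open unit grid cells of $D$. *Voxels* are the $m=N^d$ cubes $p\times(j,j+1)$. *Layer* $j$ is $D\times(j,j+1)$, for $0\le j<N$.

We identify $\sigma\in(0,\infty)^m$ with a function that is constant on each voxel. An unmarked norm is an $L^2$ norm or an operator norm, $\|\cdot\|_1$ is the $\ell^1$ norm, and $\bar v$ is the mean of $v$ over $D$.

A mean-zero current $g\in L^2(D)$ is applied at $t=0$, and the other faces are insulated. The potential $u_\sigma^g\in H^1(\Omega)/\mathbb R$ solves
$$\int_\Omega\sigma\nabla u_\sigma^g\cdot\nabla v=\int_D g\,v(\cdot,0)\qquad\text{for all }v\in H^1(\Omega).\tag{1}$$
Let $\mathcal G$ be a closed space of mean-zero currents, with orthogonal projection $\Pi$. The data are the self-adjoint operator $F(\sigma)g=\Pi\,u^g_\sigma(\cdot,0)$ on $\mathcal G$. Solving (1) by the Galerkin method in a closed subspace $V\subset H^1(\Omega)/\mathbb R$ defines $F_V(\sigma)$. We have
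$$\langle g,F_V(\sigma)g\rangle=\max_{v\in V}\Big(2\int_Dg\,v(\cdot,0)-\int_\Omega\sigma|\nabla v|^2\Big).\tag{2}$$
Hence $F_V$ is convex and nonincreasing in the Loewner order $\preceq$, and $F_V\preceq F$.

We say that $\mathcal G$ has *resolution $h$* if
$$\|v-\bar v\|\le 2^d\|\Pi v\|+h\|\nabla v\|\qquad\text{for all }v\in H^1(D).\tag{3}$$
The following spaces have this property.

* The space of all mean-zero currents.
* The span of the cosine modes of $D$ with frequency in $(0,1/h]$.
* **Electrode currents.** Divide $D$ into cubes of side $1/r$, with an integer $r\ge C_d/h$. In each, put a concentric cubic electrode of half the side. Let $\mathcal G$ consist of the mean-zero currents that are constant on each electrode and zero in the gaps. Then (3) follows from Poincaré's inequality on each small cube, applied to $v$ minus its mean over the electrode.

### 1.2 Previous results

Harrach [11] lists three open questions for inverse coefficient problems at a given resolution. How many measurements are needed? How large is the error amplification? How can one obtain globally convergent algorithms? For piecewise constant conductivities, the best answers known to us are as follows.

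**Stability.** Uniqueness is classical [16]. Alessandrini and Vessella [6] proved Lipschitz stability. Their method composes logarithmic moduli along a chain of cells (see also [5, §3]). It therefore gives a tower of exponentials whose height grows with the length of the chain. Rondi [18] showed that on cubic grids the constant grows at least exponentially in a power of $m$.

Single-exponential upper bounds are known for zeroth-order coefficients [7], through complex geometrical optics solutions [19]. For conductivities in $d\ge3$ that construction needs regularity that excludes jumps. Indeed, a recent preprint gives nonuniqueness for bounded measurable conductivities in $d=3$ [20].

**Measurements.** Harrach [10] proved that finitely many electrodes give uniqueness and Lipschitz stability, without a bound on their number. Alberti and Santacesaria [4] bound the number of measurements in terms of the stability constant. Recently it was shown that $2m+1$ random scalar measurements [2], or a single random current [14], give uniqueness almost surely; see [3] for smoother classes. These results use fewer measurements than we do, but bound neither the stability constant nor the cost of reconstruction.

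**Algorithms.** Harrach [12] proved that, with sufficiently many measurements, there *exists* a vector $c$ such that the true conductivity minimizes $c\cdot\sigma$ under a convex semidefinite constraint. The proof uses compactness. It provides neither $c$ nor the number of measurements, a difficulty examined in [1]. His solver [13] needs no such $c$, but falls back on a branch-and-bound search with no polynomial bound on its cost.

### 1.3 New results

We answer all three questions for voxel grids. The cost vector is
$$c_Q=c_j:=e^{\tau(N-j)^2}\qquad\text{for each voxel $Q$ in layer }j.$$
With a sufficiently large constant $C_0=C_0(d)$, we assume
$$\tau\ge C_0N^d\log^2(NK),\qquad \mathcal G\text{ has resolution }h=\big(C_0K^3N^{d+1}\tau\big)^{-1}.\tag{H}$$
For the least such $\tau$, it suffices to use $\big(C_dK^3N^{2d+2}\log^2(NK)\big)^{d-1}$ electrodes.

**Theorem A (explicit convex reformulation).** *Assume (H). Let $\hat\sigma\in[1,K]^m$, and let $V$ satisfy $\|F(\hat\sigma)-F_V(\hat\sigma)\|\le e^{-\tau N^2}$. The case $F_V=F$ is allowed. If $\sigma\in(0,\infty)^m$, $\delta\ge0$ and $F_V(\sigma)\preceq F_V(\hat\sigma)+\delta I$, then*
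$$\|\sigma-\hat\sigma\|_1\le 2e^{-\tau}\,c\cdot(\sigma-\hat\sigma)+e^{\tau N^2}\delta.\tag{4}$$
*Consequently:*

1. *If $Y$ is self-adjoint and $\|Y-F_V(\hat\sigma)\|\le\delta$, then every solution of*
$$\text{minimize }c\cdot\sigma\quad\text{subject to}\quad\sigma\in[1,K]^m,\quad F_V(\sigma)\preceq Y+\delta I\tag{5}$$
*satisfies $\|\sigma-\hat\sigma\|_1\le2e^{\tau N^2}\delta$. For $\delta=0$ the unique solution is $\hat\sigma$.*
2. *For all $\sigma,\hat\sigma\in[1,K]^m$ we have $\|\sigma-\hat\sigma\|_1\le e^{\tau N^2}\|F(\sigma)-F(\hat\sigma)\|$.*

For finite-dimensional $V$ and $\mathcal G$, the matrix of $F_V(\sigma)$ is $BA_\sigma^{-1}B^T$, with a stiffness matrix $A_\sigma$ that is linear in $\sigma$. This is the form studied in [13], and a Schur complement turns the constraint in (5) into a linear matrix inequality. Under our hypotheses, one semidefinite program thus replaces both the Frank–Wolfe iteration and the global search of [13]. For electrode currents and fixed $K$, Lemma 6 supplies a suitable $V$ of polynomial dimension.

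**Theorem B (polynomial time).** *Fix $d$ and an integer $K$. Use electrode currents, with $\tau\in(\log2)\mathbb N$ and $r$ within constant factors of the least values allowed by (H). There is a deterministic algorithm with the following property. Its input is $N$, a rational $\delta\in(0,1)$, and rational self-adjoint data $Y$ with $\|Y-F(\hat\sigma)\|\le\delta$ for some $\hat\sigma\in[1,K]^m$. Its output $\sigma\in\mathbb Q^m$ satisfies*
$$\|\sigma-\hat\sigma\|_1\le4e^{\tau N^2}\delta.$$
*The number of bit operations is polynomial in $N$ and the bit length of $(Y,\delta)$.*

Here $F$ is the forward map of the PDE itself. To obtain $b$ correct bits of $\hat\sigma$, it suffices to know the data to $b+O(N^{d+2}\log^2N)$ bits.

For a Lipschitz domain $\Omega'\subset\Omega$, denote the Dirichlet-to-Neumann form by
$$\Lambda_\sigma[f]=\min\Big\{\int_{\Omega'}\sigma|\nabla v|^2: v|_{\partial\Omega'}=f\Big\}.$$

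**Theorem C (arbitrary domains).** *For every Lipschitz domain $\Omega'\subset\Omega$ and all $\sigma,\hat\sigma\in[1,K]^m$,*
$$\|\sigma-\hat\sigma\|_{L^\infty(\Omega')}\le \exp\big(C_0N^{d+2}\log^2(NK)\big)\sup_{\Lambda_1[f]=1}\big|\Lambda_\sigma[f]-\Lambda_{\hat\sigma}[f]\big|.$$

This estimate is scale invariant, so it applies to any bounded Lipschitz domain cut by a cubic grid.

**Proposition D (lower bound).** *For any $\mathcal G$, if $\|\sigma-\hat\sigma\|_1\le L\|F(\sigma)-F(\hat\sigma)\|$ on $[1,K]^m$, then $L\ge2^{N-1}$.*

For fixed $d,K$, the best constant in Theorem A(2) therefore satisfies $\log\log L\asymp\log N$ as $N\to\infty$. A number of accurate data bits polynomial in $N$ is both necessary and sufficient. We do not claim that the exponent $d+2$ is optimal or that the algorithm is practical, and we do not treat unstructured meshes.

## 2. Reduction to localized potentials

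The main step is a quantitative form of Gebauer's localized potentials [8], with one set of weights for all voxels and all conductivities.

**Theorem 1.** *Assume (H). For every $\sigma\in[1,K]^m$ and every voxel $P$ there is $g\in\mathcal G$ such that $u=u^g_\sigma$ satisfies*
$$\int_P|\nabla u|^2=c_P,\qquad\int_Q|\nabla u|^2\le\frac{c_Q}{16m}\quad(Q\ne P),\qquad\|g\|^2\le e^{\tau N^2+\tau/2}.$$

We prove this in Section 3. The passage from localized potentials to a convex program follows the idea of [12]. Note that (H) gives $e^{\tau/2}\ge400m$.

**Lemma 2.** *Let $e_{PP}=c_P$ and $0\le e_{PQ}\le c_Q/(4m)$ for $Q\ne P$. Suppose $\zeta\in\mathbb R^m$ and $B\ge0$ satisfy $\sum_Qe_{PQ}\zeta_Q\ge-B$ for all $P$. Then*
$$\|\zeta\|_1\le e^{-\tau}(2c\cdot\zeta+4mB).$$

*Proof.* Put $y_Q=c_Q\zeta_Q$. The hypothesis bounds the negative parts by $y_P^-\le\|y\|_1/(4m)+B$. Hence
$$\|y\|_1=\sum_P y_P+2\sum_P y_P^-\le c\cdot\zeta+\tfrac12\|y\|_1+2mB.$$
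Finally, $\|y\|_1\ge e^\tau\|\zeta\|_1$. ∎

**Proof of Theorem A.** Apply Theorem 1 to $\hat\sigma$ and $P$, and let $u_P\in V$ be the Galerkin approximation of $u$. For every $Q$,
$$\|\nabla(u-u_P)\|^2\le\langle g,(F-F_V)(\hat\sigma)g\rangle\le e^{\tau/2}\le c_Q/(400m).$$
After multiplying $g$ by a factor at most $20/19$, the numbers $e_{PQ}=\int_Q|\nabla u_P|^2$ are as in Lemma 2, and $\|g\|^2\le2e^{\tau N^2+\tau/2}$. Taking $v=u_P$ in (2) gives
$$\int_\Omega(\sigma-\hat\sigma)|\nabla u_P|^2\ge\langle g,(F_V(\hat\sigma)-F_V(\sigma))g\rangle\ge-2\delta e^{\tau N^2+\tau/2}.$$
Lemma 2 now gives (4).

In (5), $\hat\sigma$ is feasible. A minimizer therefore has $c\cdot\sigma\le c\cdot\hat\sigma$, and (4) applies with $2\delta$. For the last assertion, take $F_V=F$ and label the two conductivities so that $c\cdot\sigma\le c\cdot\hat\sigma$. ∎

**Proof of Theorem C.** Let $\delta$ be the supremum in the statement. Take $\tau=C_0N^d\log^2(NK)$, and let $\mathcal G$ contain all mean-zero currents.

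*Boundary voxels.* Suppose $Q$ meets $\Omega'$ but is not contained in it. Then $Q$ contains a point of $\partial\Omega'$. Choose $\chi\in C_c^\infty(Q)$ with $0\le\chi\le1$ and $\chi=1$ near that point. Choose a $\Lambda_1$-orthonormal sequence $f_i$ supported in a small boundary patch where $\chi=1$.

The $\sigma$-harmonic extensions $v_i$ tend to zero weakly in $H^1(\Omega')$, hence strongly in $L^2$. Since $\chi v_i$ has trace $f_i$,
$$\sigma_Q\le\int_{\Omega'}\sigma|\nabla(\chi v_i)|^2\le\Lambda_\sigma[f_i]+o(1).$$
Cutting off the harmonic extensions instead gives $\Lambda_\sigma[f_i]\le\sigma_Q+o(1)$. The same holds for $\hat\sigma$, so $|\sigma_Q-\hat\sigma_Q|\le\delta$.

*Interior voxels.* Put $\zeta_Q=\sigma_Q-\hat\sigma_Q$ if $Q\subset\Omega'$, and $\zeta_Q=0$ otherwise. By symmetry we may assume $c\cdot\zeta\le0$. The potential $u$ of Theorem 1 for $(\hat\sigma,P)$ has $\|\nabla u\|^2\le2e^{\tau N^2}$. With $f=u|_{\partial\Omega'}$,
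$$-\delta\|\nabla u\|^2\le\Lambda_\sigma[f]-\Lambda_{\hat\sigma}[f]\le\int_{\Omega'}(\sigma-\hat\sigma)|\nabla u|^2\le\int_\Omega\zeta|\nabla u|^2+\delta\|\nabla u\|^2 .$$
Lemma 2 with $B=4e^{\tau N^2}\delta$ gives $\|\zeta\|_1\le e^{\tau N^2}\delta$. ∎

**Proof of Proposition D.** It suffices to treat the space of all mean-zero currents. Differentiate $F$ at $\sigma\equiv3/2$ in the direction $\zeta$ that equals $\zeta_j=(-1)^j\binom{N-1}j$ on layer $j$. The derivative is diagonal in the cosine basis. At frequency $\mu\ge\pi/N$ its eigenvalue is $-\frac49\sum_j\zeta_je_j$, where
$$e_j=\int_j^{j+1}\frac{\cosh 2\mu(N-t)}{\sinh^2\mu N}\,dt=ax^j+bx^{N-1-j},\qquad x=e^{-2\mu},\quad a,b>0.$$
By the binomial theorem,
$$\Big|\sum_j\zeta_je_j\Big|\le(1-x)^{N-1}(a+b)\le e_0+e_{N-1}\le\frac{\coth\mu N}{\mu}\le N.$$
On the other hand, $\|\zeta\|_1\ge N2^{N-1}$. ∎

## 3. Proof of Theorem 1

We seek a potential that decays roughly like $e^{-\lambda t}$ for a large $\lambda$. Within a layer, the equation is solved by spectral calculus. Between layers, we solve the transmission conditions stably except for about $N^d\lambda^{n-1}$ linear obstructions, up to logarithms. The target voxel carries about $\tau\lambda^{n-1}$ independent approximate solutions. By (H), some nonzero combination of them avoids all the obstructions.

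### 3.1 Constants

In this section $C$ depends only on $d$. Put
$$\Theta=NK\tau,\qquad q=\lceil C_1\log\Theta\rceil,\qquad\varepsilon=2^{-q/2}.$$
We write $X\lesssim Y$ for $X\le\Theta^CY$. **The exponent $C$ never depends on $C_0$ or $C_1$.**

We first choose $C_1=C_1(d)$ so large that each of the finitely many errors $\Theta^C\varepsilon$ below is smaller than the required negative power of $\Theta$. We then choose $C_0$. For any prescribed $C_2=C_2(d)$, hypothesis (H) with $C_0$ large gives
$$\tau\ge C_2N^dq\log\Theta.\tag{6}$$
Indeed, $\tau/\log^2(NK\tau)$ is increasing in this range, and at the least allowed $\tau$ it is at least $C_0N^d/(C\log C_0)^2$. In particular, we may assume $q\le\tau/100$ and $\Theta^C\le e^{\tau/2}$.

Let $\nu(I)=\#\{\xi\in\mathbb N_0^n:\pi|\xi|\in I\}$. Comparing lattice points with volumes, for an interval $I$ with endpoints $0\le\alpha<\beta$ and $\beta-\alpha\ge C$, we get
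$$C^{-1}(\beta-\alpha)\beta^{n-1}\le\nu(I)\le C(\beta-\alpha)\beta^{n-1}.\tag{7}$$

### 3.2 Operators on a cross-section

A *pixel coefficient* is a function $s:D\to[1,K]$ that is constant on each pixel. Write $\langle f,v\rangle_s=\int_Dsfv$, with norm $\|\cdot\|_s$. Let $L_s$ be the self-adjoint operator for this inner product associated with the form $\int_Ds\nabla f\cdot\nabla v$ on $H^1(D)$. Its spectrum is discrete and its kernel consists of the constants. Put
$$A_s=L_s^{1/2},\qquad S_s(f,v)=\langle A_s^{1/2}f,A_s^{1/2}v\rangle_s.$$
Expansion in eigenfunctions shows that
$$S_s(f,f)=\min\Big\{\int_{D\times(0,\infty)}s|\nabla U|^2:\ U(\cdot,0)=f\Big\},\tag{8}$$
with minimizer $U=e^{-tA_s}f$.

All these forms therefore live on one Hilbert space $H=H^{1/2}(D)/\mathbb R$, with norm $|f|_H^2=S_1(f,f)$, and
$$|f|_H^2\le S_s(f,f)\le K|f|_H^2,\qquad\|f-\bar f\|^2\le N|f|_H^2.\tag{9}$$
We also regard $S_s$ as an isomorphism $H\to H^*$. The spectral projections $E_s^{\le\lambda}$ and $E_s^{>\lambda}$ of $A_s$ act on $H$ and are $S_s$-orthogonal. Their ranges are denoted $H_s^{\le\lambda}$ and $H_s^{>\lambda}$.

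Let $M$ be the square root of the direct sum of the Neumann Laplacians of the individual pixels. On each pixel its eigenfunctions are $\prod_i\cos(\pi\xi_ix_i)$, with eigenvalues $\pi|\xi|$. It commutes with multiplication by pixel coefficients. Since $H^1(D)\subset\bigoplus_pH^1(p)$, the min–max principle gives
$$\dim H_s^{\le\lambda}\le N^n\nu([0,\lambda]).\tag{10}$$

### 3.3 Functions that do not see the jumps

**Lemma 3.** *Let $\alpha\ge0$ and $\alpha+2<\beta\le\Theta$. For each pixel $p$ there is a finite-dimensional space $W_p(\alpha,\beta)\subset H^1_0(p)$ of mean-zero functions with*
$$\dim W_p(\alpha,\beta)\ge\nu([\alpha+1,\beta-1))-Cq\beta^{n-1}\log\Theta\tag{11}$$
*and the following properties. Extend these functions by zero and put $W(\alpha,\beta)=\bigoplus_pW_p(\alpha,\beta)$. For all $w\in W(\alpha,\beta)$ and all pixel coefficients $s,s'$:*

**(a)** *$\|\nabla w\|\le\beta\|w\|$ and $(\alpha+1)\|w\|^2\le|w|_H^2\le\beta\|w\|^2$.*

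**(b)** *$|E_s^{\le\alpha}w|_H+|E_s^{>\beta}w|_H\lesssim\varepsilon|w|_H$.*

**(c)** *The function $w'=(s/s')w$ lies in $W(\alpha,\beta)$, and*
$$|w'|_H\lesssim|w|_H,\qquad \|S_sw-S_{s'}w'\|_{H^*}\lesssim\varepsilon|w|_H.$$

**(d)** *If $\alpha\ge q$ and $w\in W_p(\alpha,\beta)$, then $U=e^{-tA_s}w$ satisfies*
$$\int_{(D\times(0,\infty))\setminus(p\times(0,1))}|\nabla U|^2\lesssim\varepsilon|w|_H^2 .$$

*Proof. Construction.* Partition $[(\alpha+1)^2,(\beta-1)^2)$ dyadically towards both ends into at most $C\log\Theta$ intervals $I$, each no longer than its distance from $\{\alpha^2,\beta^2\}$.

For each $I$, consider the cosine polynomials $f$ on $p$ whose squared frequencies lie in $I$ and which satisfy
$$M^{2l}f=0\ \text{ on }\partial p,\qquad l=0,\dots,q-1.\tag{12}$$
The restrictions of these cosine polynomials to a face of $p$ lie in a space of dimension at most $\beta^{n-1}$. So (12) imposes at most $2nq\beta^{n-1}$ linear conditions. Let $W_p(\alpha,\beta)$ be the orthogonal sum over $I$ of the resulting spaces. This proves (11).

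*An exact identity.* A cosine polynomial $f$ has zero normal derivative on $\partial p$. If it also vanishes there, its zero extension is in $H^1(D)$, and
$$\int_Ds\nabla f\cdot\nabla v=\langle M^2f,v\rangle_s\qquad\text{for all }v\in H^1(D).$$
Thus $L_sf=M^2f$.

Now let $f$ be the component of $w$ belonging to one interval $I$, summed over all pixels. By (12), $L_s^lf=M^{2l}f$ for $0\le l\le q$. If $I$ has centre $x_0$ and half-length $\rho$, it follows that
$$\|(L_s-x_0)^qf\|_s=\|(M^2-x_0)^qf\|_s\le\rho^q\|f\|_s.\tag{13}$$
Outside $(\alpha^2,\beta^2)$ we have $|x-x_0|\ge2\rho$. So the part of $f$ with $L_s$-spectrum outside this interval has norm at most $2^{-q}\|f\|_s$.

Let $\mathsf T$ be the Taylor polynomial of $\sqrt x$ at $x_0$ of degree $q-1$. Then
$$|\sqrt x-\mathsf T(x)|\le\sqrt{x_0}\,|x/x_0-1|^q\qquad\text{for all }x\ge0.$$
For $x\le2x_0$ this follows from $\sum_{l\ge1}|\binom{1/2}l|=1$, and for $x>2x_0$ from Lagrange's remainder. Since $\mathsf T(L_s)f=\mathsf T(M^2)f$ and $\rho\le x_0/2$, (13) gives $\|A_sf-Mf\|_s\le2\beta2^{-q}\|f\|_s$. Summing over $I$,
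$$\|\mathbf 1_{[0,\alpha]\cup(\beta,\infty)}(A_s)w\|_s+\|A_sw-Mw\|_s\lesssim\varepsilon^2\|w\|.\tag{14}$$

*The four properties.* Formula (8), applied on a single pixel, shows that every extension $U$ of $w$ satisfies
$$\int_{p\times(0,\infty)}|\nabla U|^2\ge\int_pw\,Mw.\tag{15}$$
Hence $\langle Mw,w\rangle\le|w|_H^2\le\|\nabla w\|\|w\|$. Since $\|\nabla w\|=\|Mw\|$, this proves (a).

If $E$ is either projection in (b), then $S_s(Ew,Ew)\le\|A_sw\|_s\|Ew\|_s\lesssim\varepsilon^2\|w\|^2$. This proves (b).

For (c), the space $W(\alpha,\beta)$ is invariant under multiplication by $s/s'$, and (a) bounds $|w'|_H$. Since $(S_sw)(v)=\int s(A_sw)(v-\bar v)$ and $sMw=s'Mw'$, the remaining estimate follows from (9) and (14).

For (d), the total energy $\int s|\nabla U|^2$ equals $\langle A_sw,w\rangle_s$. By (15), at least $\langle Mw,w\rangle_s$ of it lies in $p\times(0,\infty)$. By (14), the rest is $\lesssim\varepsilon^2\|w\|^2$. The energy in $\{t>1\}$ is $S_s(e^{-A_s}w,e^{-A_s}w)$. This is $\lesssim\varepsilon^2|w|_H^2$ by (b), because $e^{-\alpha}\le\varepsilon$. ∎

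### 3.4 One interface

**Lemma 4.** *Let $s,s'$ be pixel coefficients and $\tau/2\le\lambda\le\Theta$. There are a closed subspace $\mathcal V\subset H$ with*
$$\operatorname{codim}\mathcal V\le CN^nq\lambda^{n-1}\log\Theta$$
*and a linear map $H^*\ni G\mapsto(\phi,a)\in H_s^{\le\lambda-q}\times H_{s'}^{>\lambda+q}$ of norm $\lesssim1$, such that*
$$(S_s+S_{s'})a-2S_s\phi=G\qquad\text{on }\mathcal V.$$

*Proof.* Write $S=S_s$, $S'=S_{s'}$, $E=E_s^{\le\lambda-q}$, $W=W(0,\lambda-q)$ and $Z=H_{s'}^{>\lambda+q}$. For $w\in W$ and $z\in Z$,
$$S(Ew,w)\ge\tfrac12|w|_H^2,\qquad|S(Ew,z)|\lesssim\varepsilon|w|_H|z|_H.\tag{16}$$
The first estimate follows from Lemma 3(b). For the second, Lemma 3(b) and (c) let us replace $S(Ew,z)$ by $S(w,z)$, and then by $S'(w',z)$. The latter equals $S'(E_{s'}^{>\lambda-q}w',z)$, which is small by Lemma 3(b).

Put $\kappa=1/(4K^2)$. On the Hilbert space $Z\times W$ define the bounded form
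$$\mathcal B\big((a,w),(z,v)\big)=(S+S')(a,z+\kappa v)+2S(Ew,z+\kappa v).$$
By (9) and (16),
$$\mathcal B\big((a,w),(a,w)\big)\ge2|a|_H^2-(2K\kappa+\Theta^C\varepsilon)|a|_H|w|_H+\kappa|w|_H^2\ge\tfrac\kappa2\big(|a|_H^2+|w|_H^2\big).$$
The Lax–Milgram lemma gives $(a,w)$, linear in $G$ and of norm $\lesssim\|G\|_{H^*}$, such that $\mathcal B((a,w),(z,v))=G(z+\kappa v)$ for all $(z,v)$. Take $\phi=-Ew$ and $\mathcal V=Z+W$.

By (16), $Z\cap W=\{0\}$. Hence $\operatorname{codim}\mathcal V=\dim H_{s'}^{\le\lambda+q}-\dim W$. By (10) and (11), this is at most
$$N^n\big(1+\nu([\lambda-q-1,\lambda+q])+Cq\lambda^{n-1}\log\Theta\big).$$
Now apply (7). ∎

### 3.5 The measurement face

Put $\mu=1/(2h\sqrt K)=\frac12C_0K^{5/2}N^{d+1}\tau$. Since $C_0\le\tau$, we have $\mu\lesssim1$. We regard currents as elements of $H^*$.

**Lemma 5.** *For each pixel coefficient $s$ there is a linear map $H^*\ni G\mapsto(g,y)\in\mathcal G\times H_s^{>\mu}$ of norm $\lesssim1$ with $S_sy-g=G$. If $|G(v)|\le B\|v-\bar v\|$ for all $v\in H$, then $S_s(y,y)\le CB^2/\mu$.*

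*Proof.* For $v\in H_s^{\le\mu}$ we have $\|\nabla v\|\le\sqrt K\mu\|v-\bar v\|$. So (3) gives $\|v-\bar v\|\le2^{d+1}\|\Pi v\|$. Also $|v|_H^2\le K\mu\|v-\bar v\|^2$.

Let $g\in\Pi H_s^{\le\mu}$ be the $L^2$ representative of the functional $\Pi v\mapsto-G(v)$. Then $\|g\|\lesssim\|G\|_{H^*}$, and $G+g$ vanishes on $H_s^{\le\mu}$. Therefore $y=S_s^{-1}(G+g)$ lies in $H_s^{>\mu}$.

Under the additional hypothesis, $\|g\|\le2^{d+1}B$. Thus
$$S_s(y,y)=(G+g)(y)\le CB\|y-\bar y\|\le CB\mu^{-1/2}S_s(y,y)^{1/2}.\qquad∎$$

### 3.6 All layers together

Fix $\sigma$ and $P=p\times(k,k+1)$. Let $s_j$ be the pixel coefficient of layer $j$. From now on, $A_j,S_j,E_j,H_j$ denote the objects belonging to $s_j$.

Put $\lambda_\pm=\tau(N-k\pm\frac14)$, so that $\tau/2\le\lambda_-<\lambda_+\le\min(2\lambda_-,2N\tau)$. Set $\lambda_j=\lambda_+$ for $j<k$ and $\lambda_j=\lambda_-$ for $j\ge k$. Define $\omega_0,\dots,\omega_N$ by $\omega_k=1$ and $\omega_j=e^{\lambda_j}\omega_{j+1}$. Direct calculation gives
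$$\frac{c_k\omega_j^2}{c_j}=\exp\Big(\frac\tau2|k-j|-\tau(k-j)^2\Big)\le e^{-\tau/2}\qquad(j\ne k).\tag{17}$$

**Step 1: the matching equations.** Let $\mathcal X$ be the Hilbert space of tuples $\mathbf x$ with components
$$g\in\mathcal G,\qquad a_j\in H_j^{>\lambda_j+q}\quad(0\le j<N),$$
$$\phi_j\in H_{j-1}^{\le\lambda_{j-1}-q}\quad(1\le j<N),\qquad b_j\in H\quad(1\le j\le N).$$
Put $\phi_N=0$. On layer $j$ define, up to an additive constant,
$$u=\omega_je^{-(t-j)A_j}a_j+\omega_{j+1}\big(e^{(j+1-t)A_j}\phi_{j+1}+e^{-(j+1-t)A_j}b_{j+1}\big).\tag{18}$$
This solves the equation in the layer, with insulated sides.

By the spectral restrictions, the three elements
$$\rho_j=e^{-\lambda_j}e^{A_j}\phi_{j+1},\qquad\rho_j'=e^{-\lambda_j}e^{-A_j}b_{j+1},\qquad\rho_j''=e^{\lambda_j}e^{-A_j}a_j$$
have $H$-norm $\lesssim e^{-q}\|\mathbf x\|\le\varepsilon\|\mathbf x\|$. The middle term of (18) equals $\omega_je^{-(t-j)A_j}\rho_j$. So (8), applied to each term, gives
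$$\|\nabla u\|_{L^2(\text{layer }j)}\lesssim\omega_j\|\mathbf x\|.\tag{19}$$

The traces of $u$ in $H$ and the downward fluxes $-\sigma\partial_tu$ in $H^*$ are as follows.

| | trace | flux |
|---|---|---|
| top of layer $j$ | $\omega_j(a_j+\rho_j+\rho_j')$ | $\omega_jS_j(a_j+\rho_j-\rho_j')$ |
| bottom of layer $j$ | $\omega_{j+1}(\phi_{j+1}+b_{j+1}+\rho_j'')$ | $\omega_{j+1}S_j(\phi_{j+1}-b_{j+1}+\rho_j'')$ |

Suppose that traces and fluxes agree at all interior interfaces, that the flux at $t=0$ is $\omega_0g$, and that the flux at $t=N$ vanishes. We can then choose the additive constants successively so that $u\in H^1(\Omega)$. Green's formula in each layer gives $u=u_\sigma^{\omega_0g}$.

Divide the conditions at depth $j$ by $\omega_j$. They become $T\mathbf x=0$, where
$$T=T_0+T_1:\mathcal X\to\mathcal Y:=H^*\times(H\times H^*)^{N-1}\times H^*.$$
Here $T_1$ collects all terms containing $\rho,\rho',\rho''$, so $\|T_1\|\lesssim\varepsilon$. The components of $T_0\mathbf x$ are

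* $S_0a_0-g$ at the top;
* $\big(a_j-\phi_j-b_j,\ S_ja_j-S_{j-1}(\phi_j-b_j)\big)$ at depth $j$, for $1\le j<N$;
* $S_{N-1}b_N$ at the bottom.

Each involves only the unknowns belonging to its own depth.

**Step 2: solvability up to few obstructions.** The bottom component of $T_0$ is invertible. The top component has a right inverse by Lemma 5, since $\mu\ge\lambda_0+q$.

To prescribe the value $(f,G)$ at an interior depth $j$, set $b_j=a_j-\phi_j-f$. The flux equation becomes
$$(S_{j-1}+S_j)a_j-2S_{j-1}\phi_j=G+S_{j-1}f.$$
Lemma 4 with $\lambda=\lambda_j\le\lambda_{j-1}$ solves it on a subspace $\mathcal V_j$.

Let $\mathcal R$ be the map on $\mathcal Y$ that restricts each interior flux component to $\mathcal V_j$ and keeps the other components. We have shown that $\mathcal RT_0$ has a right inverse $J$ with $\|J\|\lesssim1$, and that
$$\dim\ker\mathcal R\le CN^dq\lambda_+^{n-1}\log\Theta.\tag{20}$$
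Since $\|\mathcal RT_1J\|\le\frac12$, the operator $\tilde J=J(I+\mathcal RT_1J)^{-1}$ is a right inverse of $\mathcal RT$, with $\|\tilde J\|\lesssim1$.

**Step 3: many approximate solutions.** Let $W_*=W_p(\lambda_-+q,\lambda_+-q)$. By (7), (11), (6) and (20),
$$\dim W_*\ge\big(C^{-1}\tau-Cq\log\Theta\big)\lambda_+^{n-1}>\dim\ker\mathcal R.\tag{21}$$
We construct a linear map $\mathbf z:W_*\to\mathcal X$ whose only nonzero components belong to depth $k$, and for which
$$\|\mathbf z(w)\|\lesssim|w|_H,\qquad\|T\mathbf z(w)\|\lesssim\varepsilon|w|_H,\qquad S_k(a_k-w,a_k-w)^{1/2}\le\frac{|w|_H}{16\sqrt m}.\tag{22}$$

If $k\ge1$, let $\vartheta=\frac12\big(1+s_k(p)/s_{k-1}(p)\big)$ and take
$$a_k=E_k^{>\lambda_-+q}w,\qquad\phi_k=\vartheta E_{k-1}^{\le\lambda_+-q}w,\qquad b_k=(1-\vartheta)w.$$
By Lemma 3(b), dropping the projections causes errors $\lesssim\varepsilon|w|_H$. Without them, the trace mismatch is zero. The flux mismatch is $S_kw-S_{k-1}((s_k/s_{k-1})w)$, which is $\lesssim\varepsilon|w|_H$ by Lemma 3(c). This gives (22).

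If $k=0$, let $a=E_0^{>\lambda_-+q}w$. Apply Lemma 5 to $G=-S_0a$ to obtain $(g,y)$, and take $a_0=a+y$. Then $T_0\mathbf z(w)=0$. By Lemma 3(a),
$$|G(v)|\le\|A_0w\|_{s_0}\|v-\bar v\|_{s_0}\le K\lambda_+\|w\|\|v-\bar v\|,\qquad\|w\|^2\le|w|_H^2/\lambda_-.$$
Hence
$$S_0(y,y)\le\frac{CK^2\lambda_+^2}{\mu\lambda_-}|w|_H^2\le\frac{C}{C_0m}|w|_H^2.$$
Together with Lemma 3(b), this gives (22) for large $C_0$.

**Step 4: an exact solution.** Put $\mathbf x(w)=\mathbf z(w)-\tilde J\mathcal RT\mathbf z(w)$. Then
$$\mathcal RT\mathbf x(w)=0,\qquad\|\mathbf x(w)-\mathbf z(w)\|\lesssim\varepsilon|w|_H.$$
The linear map $w\mapsto T\mathbf x(w)$ sends $W_*$ into $\ker\mathcal R$. By (21), it vanishes at some $w$ with $|w|_H=1$. For this $w$ we have $\|\mathbf x(w)\|\lesssim1$, and (18) is the exact potential $u$ of a current $\omega_0g\in\mathcal G$.

**Step 5: the energies.** Let $U=e^{-(t-k)A_k}w$ for $t>k$. By (8), $\int_{t>k}|\nabla U|^2\ge|w|_H^2=1$. By Lemma 3(d), all but $\Theta^C\varepsilon$ of this integral comes from $P$. By (22), and by (19) applied to $\mathbf x-\mathbf z$,
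$$\|\nabla(u-U)\|_{L^2(\text{layer }k)}\le\frac1{16\sqrt m}+\Theta^C\varepsilon.$$
Consequently
$$\|\nabla u\|_{L^2(P)}\ge\frac12,\qquad\|\nabla u\|_{L^2((\text{layer }k)\setminus P)}\le\frac1{8\sqrt m}.$$

Multiply $u$ by a factor at most $2\sqrt{c_k}$ so that $\int_P|\nabla u|^2=c_k$. The other voxels of layer $k$ then have energy at most $c_k/(16m)$. For $j\ne k$, (19) and (17) give
$$\int_{\text{layer }j}|\nabla u|^2\le\Theta^Cc_k\omega_j^2\le\Theta^Ce^{-\tau/2}c_j\le\frac{c_j}{16m}.$$
The squared norm of the current is at most $\Theta^Cc_k\omega_0^2\le\Theta^Cc_0\le e^{\tau N^2+\tau/2}$. This proves Theorem 1. ∎

## 4. Polynomial time

We need a discretization of polynomial size with exponentially small error. We use geometric meshes, as in the $hp$ method of Babuška and Guo. The tensor structure allows a short direct proof. In this section constants depend on $d$ and $K$.

**Lemma 6.** *For electrode currents and each integer $\ell\ge2$, there is an explicit finite element space $V$ of dimension at most $(CNr\ell^3)^d$ such that*
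$$\|F(\sigma)-F_V(\sigma)\|\le C(Nr)^C2^{-\theta\ell}\qquad\text{for all }\sigma\in[1,K]^m,$$
*where $\theta=\theta(d,K)>0$. Its stiffness and load matrices are rational and computable in time polynomial in $N,r,\ell$.*

*Proof.* Dilate by $4r$, which changes norms by fixed powers of $r$. The domain becomes $(0,R)^d$ with $R=4rN$, and both $\sigma$ and $g$ are constant on unit cells. Let $\|g\|=1$ and $u=u^g_\sigma$. Then $\|g\|_\infty\le1$ and $\|\nabla u\|\le CR$.

*The space.* Mesh $[0,R]$ using the integers and the points at distance $2^{-1},\dots,2^{-\ell}$ from an integer. The *end cells*, which touch an integer, have length $2^{-\ell}$. Every other cell $I$ satisfies $2^{-\ell}\le|I|\le\operatorname{dist}(I,\mathbb Z)$.

Let $V^1$ be the space of continuous piecewise polynomials of degree at most $\ell^2$ on this mesh. Let $V=(V^1)^{\otimes d}/\mathbb R$. A nodal basis with equally spaced nodes gives the claims about dimension and computation.

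*Near the grid planes.* The right side of (1) equals
$$\int_{(0,R)^d} g\,\big(v/R-(1-t/R)\partial_tv\big).$$
After even reflection across the faces, $u$ therefore solves $\operatorname{div}\sigma\nabla u=\operatorname{div}\Phi+f$ in $\mathbb R^d$, with $|\Phi|,|f|\le1$. Meyers' theorem [17] gives $\gamma=\gamma(d,K)>0$ such that, on concentric balls,
$$\|\nabla u\|_{L^{2+\gamma}(B_1)}\le C\big(\|\nabla u\|_{L^2(B_2)}+1\big).$$
Fix any one of the $d$ coordinates, $x_i$. Hölder's inequality gives, for some $\theta>0$,
$$\|\nabla u\|_{L^2(\{\operatorname{dist}(x_i,\mathbb Z)\le3\cdot2^{-\ell}\})}\le\eta:=CR^C2^{-\theta\ell}.\tag{23}$$

*Between the grid planes.* Regard $\nabla u$ as a function of $x_i$ with values in $L^2$ of the other variables. Between consecutive integers, the coefficient and the boundary data are independent of $x_i$. So difference quotients of $u$ in $x_i$ solve the homogeneous problem there.

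Let $I$ be a cell that is not an end cell, and let $2I$ be its concentric double. Apply Caccioppoli's inequality $l$ times, with cutoffs depending only on $x_i$. This gives
$$\|\partial_i^l\nabla u\|_{L^2(I)}\le(Cl/|I|)^l\,\|\nabla u\|_{L^2(2I)}.$$
Hence $\nabla u$ extends holomorphically to the complex $|I|/C$-neighbourhood of $I$, with bound $C|I|^{-1/2}\|\nabla u\|_{L^2(2I)}$. Truncate its Chebyshev series and add an affine correction. We obtain a polynomial of degree less than $\ell^2$ that agrees with $\nabla u$ at the endpoints of $I$, with $L^2(I)$ error at most $Ce^{-\ell^2/C}\|\nabla u\|_{L^2(2I)}$.

*One-dimensional approximation.* Let $\pi_i$ be the $L^2$ projection onto $V^1$ in the variable $x_i$. Extend the polynomials just constructed affinely across the end cells, with value zero at the integers. The sup bound on the neighbouring cell, together with (23), bounds this extension by $C\eta$ in $L^2$. Therefore
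$$\|(1-\pi_i)\nabla u\|\le C\eta.\tag{24}$$

Next let $\tilde u$ agree with $u$ at the mesh nodes in $x_i$, with $\partial_i\tilde u$ on each cell equal to the $L^2$ projection of $\partial_iu$ onto polynomials of degree less than $\ell^2$. Use (23) on end cells, the exponential approximation on the other cells, and Poincaré's inequality on each cell. This yields
$$\|\partial_i(u-\tilde u)\|+2^\ell\|u-\tilde u\|\le C\eta.$$
The polynomial inverse inequality gives $\|\partial_i\pi_i(u-\tilde u)\|\le C\ell^42^\ell\|u-\tilde u\|$. Since $\pi_i\tilde u=\tilde u$,
$$\|\partial_i(u-\pi_iu)\|\le C\ell^4\eta.\tag{25}$$

*Tensor product.* Put $v=\pi_1\cdots\pi_du$ and $\pi'=\prod_{j\ne i}\pi_j$. Then
$$\partial_i(u-v)=(1-\pi')\partial_iu+\pi'\partial_i(u-\pi_iu).$$
By (24) and (25), $\|\nabla(u-v)\|\le C\ell^4\eta$. Finally,
$$0\le\langle g,(F-F_V)(\sigma)g\rangle=\min_{v\in V}\int\sigma|\nabla(u-v)|^2\le C\ell^8\eta^2\le CR^C2^{-\theta\ell}.\qquad∎$$

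We use the following form of the ellipsoid method [9, §4.3]. Let a convex body $\mathcal C\subset\mathbb R^m$ be given by a membership oracle, a rational ball inside it and a rational ball containing it. Given rational $c$ and $\eta>0$, one can find in oracle-polynomial time a rational $y$ with $\operatorname{dist}(y,\mathcal C)\le\eta$ and
$$c\cdot y\le c\cdot x+\eta\qquad\text{whenever the ball }B(x,\eta)\text{ lies in }\mathcal C,$$
provided that some such $x$ exists.

**Proof of Theorem B.** We represent operators on $\mathcal G$ by their bilinear forms in a basis of differences of electrode indicator functions. The Gram matrix is rational. Each $c_Q$ is a power of two with $O(\tau N^2)$ bits.

Apply Lemma 6 with $K+2$ in place of $K$ and $\ell=O(\log(Nr/\delta))$, so that $\|F-F_V\|\le\delta$ on $[1,K+2]^m$. Put
$$\mathcal C=\{\sigma\in[1,K+2]^m:\ F_V(\sigma)\preceq Y+\delta I\}.$$
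This compact convex set contains $\hat\sigma$, because $F_V\preceq F$. By monotonicity, it contains every point of the box that dominates $\hat\sigma$ componentwise. In particular, it contains the unit ball centred at $(K+1)\mathbf 1$. Membership of a rational point can be decided exactly in polynomial time by Gaussian elimination.

Run the ellipsoid method with $\eta=\delta/(1+2\|c\|_1)$, and output $\sigma=y+\eta\mathbf 1$. Since $B(\hat\sigma+\eta\mathbf 1,\eta)\subset\mathcal C$, we get $c\cdot(\sigma-\hat\sigma)\le\delta$. Moreover, $\sigma$ dominates some $\sigma'\in\mathcal C$, so
$$F(\sigma)\preceq F(\sigma')\preceq F_V(\sigma')+\delta I\preceq F(\hat\sigma)+3\delta I.$$
Inequality (4), applied to $F$ itself, gives
$$\|\sigma-\hat\sigma\|_1\le2e^{-\tau}\delta+3e^{\tau N^2}\delta\le4e^{\tau N^2}\delta.\qquad∎$$
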